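\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\av}[1]{\langle #1\rangle_R}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title[Stable solutions of the biharmonic Gel'fand equation]{Classification of the stable entire solutions of the biharmonic Gel'fand equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all stable solutions of $\Delta^2u=e^u$ in $\R^N$ for $N\le 11$. Each of them depends on $k\ge5$ variables and is the smallest solution with a prescribed quadratic behavior in these variables. The classification fails in dimension $12$.
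\end{abstract}

\maketitle

\section{Introduction}

By a theorem of A. Farina \cite{Fa1}, the Gel'fand equation $-\Delta u=e^u$ has no stable solution in $\R^N$ when $N\le9$. For $3\le N\le 9$, E.N. Dancer and A. Farina \cite{DF} showed that no solution is even stable outside a compact set. The fourth-order equation
\begin{equation}\label{eq}
\Delta^2u=e^u\qquad\text{in }\R^N
\end{equation}
behaves differently. A classical solution is \emph{stable} if
\begin{equation}\label{stab}
\int e^u\varphi^2\,dx\le\int|\Delta\varphi|^2\,dx
\end{equation}
for all $\varphi\in C_c^\infty(\R^N)$. It is \emph{stable outside a compact set} if \eqref{stab} holds for all $\varphi$ supported outside some fixed compact set, as is the case when its Morse index is finite. Cut-off functions rule out stable solutions for $N\le4$. They exist in every dimension $N\ge5$, so a classification has to take the place of the Liouville theorem.

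Radial solutions are well understood \cite{AGG,BFFG,DGGW,Wa}. Without symmetry, L. Dupaigne, M. Ghergu, O. Goubet and G. Warnault \cite{DGGW} proved two results. If $5\le N\le12$ and $u$ is stable outside a compact set, the spherical averages of $\Delta u$ cannot tend to zero at infinity. On the other hand, for $N\ge5$ there are nonradial stable solutions with
\begin{equation}\label{asym}
u(x)=-P(x)+O(|x|^{4-N})\quad\text{as }|x|\to\infty,
\end{equation}
where $P$ is a positive definite quadratic form. They asked whether every stable solution behaves in this way when $5\le N\le12$, up to the invariances of the equation. The later work known to us \cite{FF,GHYZ,HuYe} treats polyharmonic or weighted equations, and concerns existence and radial solutions.

Our aim is to find the stable solutions themselves, with no assumption on their symmetry or growth. We begin with the candidates. For $k\ge5$, let $K_k(y)=c_k|y|^{4-k}$ be the fundamental solution of $\Delta^2$ in $\R^k$. Given a positive definite quadratic form $P$ on $\R^k$ and $c\in\R$, consider the problem
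\begin{equation}\label{int}
U=c-P+K_k*e^U\quad\text{in }\R^k,\qquad U+P\in L^\infty(\R^k).
\end{equation}
Its solutions are smooth, and satisfy $\Delta^2U=e^U$ and $U=c-P+O(|y|^{4-k})$.

\begin{proposition}\label{family}
There is $c^*(P)\in\R$ such that \eqref{int} has a solution for $c<c^*(P)$ and none for $c>c^*(P)$. If $k\le12$, it has a solution for $c=c^*(P)$. Whenever \eqref{int} is solvable, it has a smallest solution $U_{P,c}$, and $U_{P,c}$ is stable.
\end{proposition}

Our main result says that up to dimension $11$ there is nothing else.

\begin{theorem}\label{main}
Let $5\le N\le11$. A solution $u$ of \eqref{eq} is stable if and only if, after a rigid motion,
$$u(x)=U_{P,c}(x_1,\dots,x_k)$$
for some $5\le k\le N$, some positive definite quadratic form $P$ on $\R^k$, and some $c\le c^*(P)$.
\end{theorem}

\begin{remark}
The scaling $u(\lambda x)+4\ln\lambda$ reduces to the case $c=0$. So the question of \cite{DGGW} has a positive answer for $N=5$. For $6\le N\le11$ it has a positive answer once the variables on which $u$ does not depend are discarded.
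\end{remark}

\begin{remark}
The function $U_{P,c}$ is the limit of the iteration \eqref{iter} below. Hence it is invariant under every isometry preserving $P$, and it is even and nonincreasing in each principal direction of $P$. Theorem \ref{main} is therefore also a symmetry result. For instance, if $N\le 11$ and $u$ is stable with $u(x)/|x|^2$ convergent at infinity, then $u$ is radial about some point.
\end{remark}

The same family describes the solutions of finite Morse index at infinity.

\begin{theorem}\label{outside}
Let $5\le N\le11$ and let $u$ be a solution of \eqref{eq} which is stable outside a compact set. After a rigid motion, there are $k$, $P$ and $c$ as in Theorem \ref{main} such that $u(x)-U_{P,c}(x_1,\dots,x_k)$ is nonnegative and tends to $0$ as $|x|\to\infty$.
\end{theorem}

If $u$ is stable outside a compact set, we shall see that $-R^{-2}u(Rx)$ converges in $L^1_{loc}$, as $R\to\infty$, to a nonnegative quadratic form $P$. We call $P$ the \emph{quadratic part} of $u$, and its rank the \emph{rank} of $u$. The Liouville theorem of \cite{DGGW} says that the rank is not zero when $N\le12$. The heart of Theorem \ref{main} is the following rigidity result, which holds in every dimension.

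\begin{theorem}\label{rigid}
Let $N\ge5$ and let $u$ be a stable solution of \eqref{eq}, bounded above and of rank $k\ge5$. After a rigid motion, its quadratic part $P$ depends on $y=(x_1,\dots,x_k)$ only, and $u=c-P+K_N*e^u$ for some $c\le c^*(P)$. Moreover, $u(x)=U_{P,c}(y)$ in each of the following cases:
\begin{itemize}
\item $c<c^*(P)$;
\item $N-k\le7$;
\item $k\ge6$ and $N-k\le15$.
\end{itemize}
\end{theorem}

Dimension $12$ belongs to the range of the Liouville theorem of \cite{DGGW}, but not to that of our classification.

\begin{theorem}\label{twelve}
Let $N=12$.
\begin{itemize}
\item A solution which is stable outside a compact set has rank at least $2$. The conclusions of Theorems \ref{main} and \ref{outside} hold for solutions of rank at least $5$.
\item For every positive definite quadratic form $P$ on $\R^3$, there is a stable solution $u(y,z)$, $(y,z)\in\R^3\times\R^9$, with quadratic part $P(y)$ and such that
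$$u(y,z)=-P(y)-\ln|z|+O(1)\quad\text{for } |z|\ge1+|y|.$$
\end{itemize}
\end{theorem}

\begin{remark}
Adding variables, we see that Theorem \ref{main} fails for every $N\ge12$. For $N=12$ we do not classify the solutions of rank $3$, and we do not decide whether the ranks $2$ and $4$ occur.
\end{remark}

\begin{remark}
The following picture guides the proofs, although no limit equation is used in them. The density $e^u$ concentrates near the kernel $\R^n$ of $P$, where $n=N-k$. If $k\le3$, the trace of $u$ on this kernel obeys, at large scales, the fractional Gel'fand equation $(-\Delta)^sw=e^w$ with $2s=4-k$. The singular solution of that equation is stable for $s=1/2$ and $n=9$ (see \cite{HY,Ro}), and $12=3+9$. Rank $4$ is the degenerate limit $s\to0$. If $k\ge5$ and $c=c^*(P)$, the difference $u-U_{P,c}$ obeys a Lane--Emden equation with exponent $2$.
\end{remark}

Several ideas are borrowed. The representation in Lemma \ref{rep} follows C.-S. Lin \cite{Lin} and A. Hyder and W. Yang \cite{HY}. The lower bound \eqref{lower} also has a counterpart in \cite{HY}, where a Liouville theorem for $0<s<1$ is proved by a monotonicity formula, under the condition $Q>1$ of Section \ref{s:low}. Comparing a stable solution with another solution through convexity is classical \cite{BV}. The powers used in Section \ref{s:rigid} are those of \cite{Fa2}, and we handle them by an inequality of Stroock--Varopoulos type \cite{Va}.

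\medskip\noindent{\bf Notation.} We write $V=e^u$ and $K=K_N$, so that $c_N^{-1}=2(N-2)(N-4)|S^{N-1}|$. We set $\E(f)=\iint K(x-x')f(x)f(x')\,dx\,dx'$. The space $\mathcal D$ is the completion of $C_c^\infty(\R^N)$ for the norm $\|\Delta\varphi\|_2$. If $f$ is bounded with compact support, or is a nonnegative measure with $\E(f)<\infty$, then $K*f\in\mathcal D$ and $\|\Delta(K*f)\|_2^2=\E(f)$. Balls are denoted by $B_R$ in $\R^N$ and by $B'_R$ in $\R^n$. Unless otherwise stated, the constants in $\lesssim$ and $O(\cdot)$ may depend on $u$. In double integrals, a prime means evaluation at $x'$.

\section{The quadratic part}\label{s:quad}

In this section $N\ge5$, and $u$ is a solution of \eqref{eq} which is stable outside a compact set. We first put stability in a dual form. Below, $f$ is either bounded with compact support, or nonnegative and measurable.

\begin{lemma}\label{dual}
{\rm(i)} We have $\int V\varphi^2\lesssim\int|\Delta\varphi|^2$ for $\varphi\in\mathcal D$. In particular,
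\begin{equation}\label{morrey}
\int_{B_r(x)}V\lesssim r^{N-4}\qquad\text{for all }x\in\R^N,\ r>0.
\end{equation}
{\rm(ii)} If $\rho$ is large, $f$ vanishes in $B_\rho$ and $\varphi\in\mathcal D$, then
$$\E(f)\le\Big(1+\frac C\rho\Big)\int\frac{f^2}V,\qquad\int_{|x|>\rho}V\varphi^2\le\Big(1+\frac C\rho\Big)\int|\Delta\varphi|^2.$$
{\rm(iii)} Any solution of \eqref{eq} is stable if and only if $\E(f)\le\int f^2/V$ for all $f$. This holds if $K*(Vh)\le h$ for some function $h$ with $0<h<\infty$ a.e.
\end{lemma}

\begin{proof}
Cutting $\varphi$ off near the compact set, we find a fixed ball $B$ such that
\begin{equation}\label{cut}
\int V\varphi^2\le\int|\Delta\varphi|^2+C\|\varphi\|_{H^2(B)}^2 .
\end{equation}
The Sobolev inequality gives (i), and \eqref{morrey} follows by testing with a cut-off function.

For (ii), by monotone convergence we may take $f$ bounded with compact support. Let $\varphi=K*f$ and $I=\int f^2/V$. By the Cauchy--Schwarz inequality and \eqref{morrey},
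$$\|\varphi\|^2_{H^2(B)}\lesssim\Big(\int|f||x|^{4-N}\Big)^2\le I\int_{|x|>\rho}V|x|^{8-2N}\lesssim \frac I\rho .$$
Hence $\E(f)^2=(\int f\varphi)^2\le I\int V\varphi^2\le I(\E(f)+CI/\rho)$, which gives the first inequality. For the second one, take $\varphi\in C_c^\infty(\R^N)$ and $f=V\varphi\one_{|x|>\rho}$, and use $\int f\varphi\le\E(f)^{1/2}\|\Delta\varphi\|_2$.

The same two computations, with no error term, prove the equivalence in (iii). The last assertion is Schur's test: use $2|ff'|\le f^2V'h'/(Vh)+f'^2Vh/(V'h')$.
\end{proof}

Thanks to \eqref{morrey}, we may define
$$w(x)=\int\big(K(x-x')-K(x')\one_{|x'|>1}\big)V(x')\,dx',\qquad\Lambda(R)=\int_{1<|x|<R}KV .$$
Then $\Delta^2w=V$ and $\Lambda(R)\lesssim\ln R$ for $R\ge2$. Again by \eqref{morrey}, for $R\ge 1$ and $|x|\le R$,
\begin{equation}\label{wloc}
w(x)=\int_{B_{2R}}K(x-x')V(x')\,dx'-\Lambda(2R)+O(1).
\end{equation}

\begin{lemma}\label{rep}
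After a rigid motion, $u=\mathrm{const}-P(y)+w$, where $x=(y,z)\in\R^k\times\R^n$, $0\le k\le N$, and $P$ is a positive definite quadratic form on $\R^k$.
\end{lemma}

\begin{proof}
By \eqref{wloc} and \eqref{morrey}, the average of $|w|$ on $B_R$ is $O(\ln R)$. The function $h=u-w$ is biharmonic, and $h^+\le V+|w|$ has average $O(\ln R)$ on $B_R$. The average of $h$ on $B_R$ is $h(0)+R^2\Delta h(0)/(2N+4)$, so that of $|h|$ is $O(R^2)$. By interior estimates, $h$ is a polynomial of degree at most $2$.

By Jensen's inequality and \eqref{morrey}, the averages of $u$ on unit balls are bounded above. Also $w\ge-C\ln(2+|x|)$ by \eqref{wloc}. Hence $h\le C\ln(2+|x|)$, and a quadratic polynomial with this property has the stated form.
\end{proof}

In particular $-R^{-2}u(Rx)\to P$ in $L^1_{loc}$. From now on we use these coordinates, and we set
$$g(y)=\frac{e^{-P(y)}}{\int_{\R^k} e^{-P}},\qquad m(z)=\int_{\R^k}V(y,z)\,dy .$$
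If $k=0$, this means $g=1$ and $m=V$.

\begin{lemma}\label{bounded}
If $N\le12$, then $u$ is bounded above. If in addition $u$ is stable, the bound depends only on $N$ and $P$.
\end{lemma}

\begin{proof}
Let $x_0$ be such that $u$ is stable in $B_4(x_0)$ and $u(x_0)\ge4\ln2$. As in the usual doubling argument, let $x_1$ maximize $(1-|x-x_0|)e^{u(x)/4}$ in $B_1(x_0)$, and set $r=e^{-u(x_1)/4}$. Then $u(x_1)\ge u(x_0)$ and $r\le(1-|x_1-x_0|)/2$. So $V\le16r^{-4}$ in $B_r(x_1)$.

Test \eqref{stab} with $|x-x_1|^{-(N-4)/2}$, cut off in $\{r/2<|x-x_1|<r\}$ and in $\{2<|x-x_1|<3\}$. Since $\Delta|x|^{-(N-4)/2}=-\frac14N(N-4)|x|^{-N/2}$, we obtain
$$\int_{B_2(x_1)}K(x_1-x)V(x)\,dx\le C+\frac{N^2(N-4)}{32(N-2)}\ln\frac1r\le C+\frac9{10}u(x_1).$$
By \eqref{morrey}, it follows that $w(x_1)-w(x)\le C+\frac9{10}u(x_1)$ for $x\in B_1(x_1)$. Average this over $B_1(x_1)$. The average of $P$ there is $P(x_1)$ plus a constant, and the average of $u$ is at most $C$. Hence $u(x_1)\le C+\frac9{10}u(x_1)$. This bounds $u(x_0)$ for all large $|x_0|$, and for all $x_0$ if $u$ is stable. In the latter case the constant in \eqref{morrey} depends only on $N$.
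\end{proof}

\begin{lemma}\label{gauss}
If $u$ is bounded above, then $w$ is Lipschitz continuous, $m$ is bounded, and
\begin{equation}\label{profile}
e^{-C|y|}g(y)m(z)\lesssim V(y,z)\lesssim e^{C|y|}g(y)m(z)\lesssim e^{-P(y)/2}m(z).
\end{equation}
The constants depend only on $N$, $P$, $\sup u$ and the constant in \eqref{morrey}.
\end{lemma}

\begin{proof}
We have $|\nabla w(x)|\lesssim\int|x-x'|^{3-N}V(x')\,dx'\lesssim1$. So $V(y,z)$ lies between $V(0,z)e^{-P(y)\pm C|y|}$. Integrating in $y$, we see that $m(z)$ is comparable to $V(0,z)$.
\end{proof}

\section{The minimal solutions}\label{s:min}

This section contains the proof of Proposition \ref{family}. We work in $\R^k$ and consider the increasing sequence
\begin{equation}\label{iter}
U_0=c-P,\qquad U_{j+1}=c-P+K_k*e^{U_j}.
\end{equation}
It stays below every solution of \eqref{int} with a parameter $c'\ge c$. If such a solution exists, the sequence therefore converges to the smallest solution $U_{P,c}$, which increases with $c$. If $c$ is very negative, then $U_j\le c-P+1$ for all $j$, so that \eqref{int} is solvable. Let $c^*=c^*(P)$ be the supremum of the admissible values of $c$.

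Let $V_0=e^{U_{P,c}}$. The operator $f\mapsto V_0^{1/2}K_k*(V_0^{1/2}f)$ on $L^2(\R^k)$ is compact and self-adjoint, and has a positive kernel. So its norm $\lambda$ is an eigenvalue with a positive eigenfunction. After a bootstrap, this provides a function $\Phi$ with
\begin{equation}\label{eigen}
K_k*(V_0\Phi)=\lambda\Phi,\qquad(1+|y|)^{4-k}\lesssim\Phi\le1 .
\end{equation}
By Lemma \ref{dual}(iii), $U_{P,c}$ is stable if and only if $\lambda\le1$.

Let $c<c'<c^*$ and $v=U_{P,c'}-U_{P,c}\ge0$. Then
$$v=c'-c+K_k*\big(V_0(e^v-1)\big)\ge c'-c+K_k*(V_0v).$$
Multiplying by $V_0\Phi$ and integrating, we get $(1-\lambda)\int V_0\Phi v>0$. Thus
\begin{equation}\label{strict}
\lambda<1\qquad\text{if }c<c^*.
\end{equation}
In particular $U_{P,c}$ is stable for $c<c^*$. So $\int_{B_1}e^{c-P}\le C(k)$, and $c^*$ is finite. If \eqref{int} is solvable for $c=c^*$, then $U_{P,c^*}$ is the increasing limit of $U_{P,c}$, and so it is stable too. Finally, if $k\le12$, Lemmas \ref{bounded} and \ref{gauss} give $e^{U_{P,c}}\le Ce^{-P/2}$ uniformly for $c<c^*$. The increasing limit then solves \eqref{int} with $c=c^*$. \hfill\qed

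\section{A rigidity theorem}\label{s:rigid}

We now prove Theorem \ref{rigid}. Suppose at first only that $u$ is stable outside a compact set, bounded above and of rank $k\ge5$. Since $\int_{\R^n}K(y,z)\,dz=K_k(y)$, \eqref{profile} shows that $K*V$ is finite and differs from $w$ by a constant. So, for some $c$,
\begin{equation}\label{urep}
u=c-P+K*V,\qquad0\le K*V\lesssim(1+|y|)^{4-k}.
\end{equation}
The iterates \eqref{iter}, seen as functions on $\R^N$, stay below $u$. Hence \eqref{int} is solvable, $c\le c^*(P)$, and
\begin{equation}\label{above}
v:=u-U_{P,c}(y)\quad\text{is nonnegative and bounded.}
\end{equation}
Assume now that $u$ is stable. We must show that $v=0$.

\step1 \emph{A quadratic form.} Take $V_0$, $\Phi$ and $\lambda\le1$ from Section \ref{s:min}, and regard $V_0$ and $\Phi$ as functions on $\R^N$. Let
$$\nu=V_0\Phi,\qquad F=\frac{e^v-1}\Phi .$$
Then $v\le F\lesssim(1+|y|)^{k-4}$. Moreover $K*\nu=\lambda\Phi$ and $K*(\nu F)=K*(V-V_0)=v$. Define
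\begin{align}
\Q(f_1,f_2)&=\int\nu\Phi f_1f_2-\iint K(x-x')\nu\nu'f_1'f_2\label{Q1}\\
&=\frac12\iint K(x-x')\nu\nu'(f_1-f_1')(f_2-f_2')+(1-\lambda)\int\nu\Phi f_1f_2 .\label{Q2}
\end{align}
Choose $1<p<2+\sqrt2$, and $0<\ell<2$ with $\ell\le k-4$. If $c=c^*(P)$, we also require
\begin{equation}\label{range}
n<\ell(2p+1).
\end{equation}
This is possible under our assumptions, since $5+2\sqrt2>15/2$.

For $R\ge1$, let $\eta(z)=(1+|z|/R)^{-(n+\ell)/2}$, with $\eta=1$ if $n=0$. We claim that
\begin{equation}\label{comm}
\int K(x-x')\nu(y')\big(\eta(z)-\eta(z')\big)^2dx'\lesssim R^{-\ell}\eta(z)^2 .
\end{equation}
Indeed, $K(y,z)\lesssim|z|^{-n-\ell}|y|^{4+\ell-k}$ and $\int|y-y'|^{4+\ell-k}\nu(y')\,dy'\lesssim1$. It remains to estimate $\int|z-z'|^{-n-\ell}(\eta-\eta')^2dz'$, and by scaling we may take $R=1$. Where $|z-z'|\le(1+|z|)/2$, use $|\eta-\eta'|\lesssim\eta|z-z'|/(1+|z|)$. Elsewhere, use $(\eta-\eta')^2\le\eta^2+\eta'^2$ and $\int\eta^2<\infty$. This proves \eqref{comm}.

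\step2 \emph{The test function.} For $\delta>0$, let $G(s)=s^p$ on $[0,\delta]$, and extend $G$ by its tangent line for $s>\delta$. Thus $G$ is convex and $G(s)\le s^p$. Set
$$H(s)=\int_0^sG'(\sigma)^2d\sigma,\qquad\theta(s)=\frac{G(s)^2}{sH(s)},\qquad\theta_p=\frac{2p-1}{p^2}.$$
Note that $\theta_p>1/2$, and that $\theta\le1$ by the Cauchy--Schwarz inequality. We have $\theta=\theta_p$ on $(0,\delta]$, and
$$\theta\big(\delta(1+\sigma)\big)=\theta_p\,\frac{(1+p\sigma)^2}{(1+\sigma)(1+(2p-1)\sigma)}\qquad\text{for }\sigma>0 .$$
So $\theta\ge\theta_p$ everywhere, and $\theta(s)\to1$ as $s/\delta\to\infty$.

Next, the function
$$r(s)=\frac{e^s-1-s}{(e^s-1)(1-e^{-s})},\qquad s>0,$$
satisfies $r<1$ and $r(0^+)=1/2$. Choose $s_1>0$ such that $\sup_{(0,s_1]}r<\theta_p$. Where $v\ge s_1$, the values $r(v)$ stay away from $1$, because $v$ is bounded, while $F\ge s_1$. So we can fix $\delta$ and $\eps>0$ such that
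\begin{equation}\label{margin}
r(v)\le(1-2\eps)\theta(F)\qquad\text{wherever }v>0 .
\end{equation}

We also need the following inequality, for $A,B,a,b\ge0$:
\begin{multline}\label{SV}
(A-B)\big(H(A)a^2-H(B)b^2\big)\\
\ge(1-\eps)\big(G(A)a-G(B)b\big)^2-C_\eps\big(G(A)^2+G(B)^2\big)(a-b)^2 .
\end{multline}
To see this, assume $A\ge B$ and let $D=G(A)-G(B)$. By the Cauchy--Schwarz inequality, $(A-B)(H(A)-H(B))\ge D^2$. By convexity, $(A-B)H(B)\le(A-B)G'(B)G(B)\le DG(B)$. So the left-hand side of \eqref{SV} is at least
$$D^2a^2-DG(B)|a-b|\big(2a+|a-b|\big).$$
Since $G(A)a-G(B)b=Da+G(B)(a-b)$, Young's inequality gives \eqref{SV}.

\step3 \emph{The main estimate.} Write $G$ and $H$ for $G(F)$ and $H(F)$, and let
$$Y=\int\nu\Phi G^2\eta^2(1-e^{-v}).$$
All integrals below converge absolutely, because $\nu$ has Gaussian decay in $y$ and $\eta^2$ is integrable in $z$. By \eqref{Q1} and \eqref{margin},
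$$\Q(F,H\eta^2)=\int\nu H\eta^2(e^v-1-v)=\int\nu\Phi G^2\eta^2(1-e^{-v})\frac{r(v)}{\theta(F)}\le(1-2\eps)Y .$$
Since $u$ is stable, Lemma \ref{dual}(iii) gives $\E(\nu G\eta)\le\int\nu^2G^2\eta^2/V=\int\nu\Phi G^2\eta^2e^{-v}$. In other words,
$$\Q(G\eta,G\eta)\ge Y .$$
Finally, \eqref{Q2}, \eqref{SV}, \eqref{comm} and the inequality $FH\ge G^2$ yield
$$\Q(F,H\eta^2)\ge(1-\eps)\Q(G\eta,G\eta)+\eps(1-\lambda)\int\nu\Phi G^2\eta^2-CR^{-\ell}\int\nu G^2\eta^2 .$$
Combine these three inequalities, and note that $1-e^{-v}=e^{-v}\Phi F\gtrsim\Phi F$. We obtain
\begin{equation}\label{cacc}
\int\nu\big(\Phi^2F+(1-\lambda)\Phi\big)G^2\eta^2\le C_1R^{-\ell}\int\nu G^2\eta^2,
\end{equation}
with $C_1$ independent of $R$.

\step4 \emph{Conclusion.} Let $\Sigma_R$ be the set where $\Phi^2F+(1-\lambda)\Phi<2C_1R^{-\ell}$. The contribution of its complement to the right-hand side of \eqref{cacc} can be absorbed. So the left-hand side is at most $2C_1R^{-\ell}\int_{\Sigma_R}\nu G^2\eta^2$.

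If $c=c^*(P)$, we use that $G\le F^p\lesssim(R^\ell\Phi^2)^{-p}$ on $\Sigma_R$. Since $\int\nu\Phi^{-4p}\,dy<\infty$, the bound is $O(R^{n-\ell(2p+1)})$, which tends to $0$ by \eqref{range}. If $c<c^*(P)$, then $\lambda<1$ by \eqref{strict}. So $1+|y|\gtrsim R^{\ell/(k-4)}$ on $\Sigma_R$, and the bound tends to $0$ by the Gaussian decay of $\nu$.

In both cases $\eta$ increases to $1$ as $R\to\infty$, and we get $\int\nu\Phi^2FG^2=0$. Hence $v=0$. \hfill\qed

\section{Solutions of rank at most three}\label{s:low}

In the rest of the paper $5\le N\le12$, so that Lemmas \ref{bounded} and \ref{gauss} apply. We set $\kappa=c_N|S^{n-1}|$. We shall use the composition formula for Riesz kernels \cite[Chapter V]{St}: for $s>0$, $0<\gamma<n-2s$ and a unit vector $e\in\R^n$,
\begin{multline}\label{riesz}
M_{n,s}(\gamma):=\frac1{|S^{n-1}|}\int_{\R^n}|e-z|^{2s-n}|z|^{-\gamma-2s}dz\\
=\frac{\Gamma(\frac n2)\,\Gamma(s)\,\Gamma(\frac\gamma2)\,\Gamma(\frac{n-\gamma}2-s)}{2\,\Gamma(\frac n2-s)\,\Gamma(\frac\gamma2+s)\,\Gamma(\frac{n-\gamma}2)} .
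\end{multline}
With $d=\frac n2-s$, this gives
$$2sM_{n,s}(d)=Q(d,s):=\frac{\Gamma(1+s)\,\Gamma(d+s)\,\Gamma(\frac d2)^2}{\Gamma(d)\,\Gamma(\frac d2+s)^2}.$$

\begin{proposition}\label{low}
Let $u$ be stable outside a compact set and of rank $k\le3$. Then $N=12$ and $k\in\{2,3\}$.
\end{proposition}

\begin{proof}
Let $s=(4-k)/2$, so that $d=(N-4)/2$, and write $M=M_{n,s}(d)$. We compare two bounds on $\Lambda(R)$.

By \eqref{wloc}, $V\gtrsim e^{-\Lambda(2R)}$ on $B_R\cap\{|y|<1\}$. This set has measure comparable to $R^n$, so \eqref{morrey} gives
\begin{equation}\label{lower}
\Lambda(R)\ge2s\ln R-C .
\end{equation}

Let $f$ be the measure $|z|^{-d-2s}\one_{1<|z|<R}\,dz$ carried by $\{y=0\}$, and let $\varphi=K*f$. By \eqref{riesz}, $\varphi(0,z)\le\kappa M|z|^{-d}$. Hence
$$\int|\Delta\varphi|^2=\E(f)\le\kappa M|S^{n-1}|\ln R .$$
Fix $\eps>0$. By scaling and monotone convergence, for all large $L$, independently of $R$, we have $\varphi\ge(1-\eps)\kappa M|z|^{-d}$ on the set
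$$\mathcal C=\{L<|z|<R/L,\ |y|\le|z|/L\}.$$
Since $K\le c_N|z|^{-2d}$, Lemma \ref{dual}(ii) gives
$$\int_{\mathcal C}KV\le\frac{1+C/L}{(1-\eps)^2M}\ln R .$$
By \eqref{profile}, the rest of $\{1<|x|<R/L\}$ contributes to $\Lambda(R/L)$ an amount which is bounded independently of $R$. Compare with \eqref{lower}, and let $R\to\infty$, then $L\to\infty$, then $\eps\to0$. We obtain $Q(d,s)\le1$.

The digamma function $\psi=\Gamma'/\Gamma$ is strictly concave, so $Q$ is strictly decreasing in $d$. For $N=12$,
$$Q(4,s)=\frac{(s+2)(s+3)}{6(s+1)}$$
equals $\frac{35}{36},\ 1,\ \frac{21}{20},\ \frac{10}9$ for $k=3,2,1,0$ respectively. This excludes $k\le1$ for $N\le12$, and $k=2$ for $N\le11$. Finally, $Q(\frac72,\frac12)=\frac85\,\Gamma(\frac74)^2/\Gamma(\frac94)^2=1.05\ldots$, which excludes $k=3$ for $N\le11$.
\end{proof}

The case $k=0$ is a new proof of the Liouville theorem of \cite{DGGW}.

\section{Solutions of rank four}\label{s:four}

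When $k=4$ we have $s=0$ and $Q=1$. The two bounds of the previous section then agree at leading order, and we have to compute the next one.

\begin{proposition}\label{four}
If $N\le11$, no solution which is stable outside a compact set has rank $4$.
\end{proposition}

Suppose that $u$ is such a solution. Here $n=N-4$ and $K(y,z)=c_N(|y|^2+|z|^2)^{-n/2}$. Adding a constant to $w$, we write $V=ge^w$. Throughout, $R=e^t$ is large and $\av\cdot$ is the average over $z\in B'_R$. We let $\bar V_R(y)=\av{V(y,\cdot)}$ and $\bar m(t)=\av m$, and we let $\tilde m(t)$ be the average of $m$ on $\partial B'_R$.

\step1 \emph{The average of $m$ on any ball of radius $r\ge2$ is $O(1/\ln r)$.}

Let $f$ be the indicator function of $\{|y|<1\}\times B'_r(z_0)$. On this set, $K*f$ is comparable to $\ln r$, so $\E(f)\lesssim r^n\ln r$. Lemma \ref{dual}(i) with $\varphi=K*f$ and \eqref{profile} give $(\ln r)^2\int_{B'_r(z_0)}m\lesssim r^n\ln r$.

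\step2 \emph{Let $V_h(y,z)=V(y,z+h)$. There is $a\in(\frac12,1)$ such that, for $|h|\le R$,}
\begin{align}
\int_{|z|<R}|V-V_h|\,dx&\lesssim R^nt^{-1-a},\label{osc1}\\
\int_{|z|<R}\frac{|V-V_h|^3}{(V+V_h)^2}\,dx&\lesssim R^nt^{-1-3a}.\label{osc3}
\end{align}

By Step 1, \eqref{osc1} holds with $a=0$. We assume \eqref{osc1} for some $a\in[0,1)$, and we prove both estimates with $a'=\frac13(1+a+\frac an)$ in place of $a$. The iterates of $a\mapsto a'$ increase to $\frac n{2n-1}>\frac12$, so finitely many rounds suffice.

Averaging \eqref{osc1} in $h$ gives $\int_{|z|<r}|V-\bar V_r|\lesssim r^nt^{-1-a}$ for $r\ge R$. Summing over $r=2^jR$, we deduce that
\begin{equation}\label{tail}
\int\frac R{(R+|z|)^{n+1}}\,|V(y,z)-\bar V_R(y)|\,dx\lesssim t^{-1-a}.
\end{equation}
Let $\eta(z)=\chi(z/R)$, where $\chi\in C_c^\infty(B'_2)$ is radial, $0\le\chi\le1$ and $\chi=1$ on $B_1'$. Split $K=K^1+K^2$ with $K^1=K\eta$. For $|z|\le2R$, the kernel $K^2(y-y',z-z')-K^2(y-y',z+h-z')$ is $O(R(R+|z'|)^{-n-1})$, and its integral in $z'$ vanishes. So \eqref{tail} gives
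$$\ln\frac V{V_h}=w(y,z)-w(y,z+h)=K^1*(V-V_h)+O(t^{-1-a}).$$
Let $\mu=(V-V_h)^+$. Where $\mu>0$, the left-hand side equals $-\ln(1-\mu/V)\ge\mu/V+\mu^2/(2V^2)$. Multiply by $\mu\eta^2$, integrate and symmetrize. This yields
\begin{multline}\label{two}
\int\frac{\mu^2\eta^2}V+\frac12\int\frac{\mu^3\eta^2}{V^2}\\
\le\E(\mu\eta)+\frac12\iint K^1(x-x')\mu\mu'(\eta-\eta')^2+CR^nt^{-2-2a}.
\end{multline}

Apply Lemma \ref{dual}(ii) to $\mu\eta\one_{|x|>\sqrt R}$. The remaining part of $\mu\eta$ has mass $O(R^{n/2})$, and $K*(\mu\eta)\lesssim t$. Hence
$$\E(\mu\eta)\le\int\frac{\mu^2\eta^2}V+CR^{n-1/2}t .$$

In the double integral of \eqref{two} we have $|z|,|z'|\le4R$, and $K^1(\eta-\eta')^2\lesssim R^{-2}|z-z'|^{2-n}\one_{|z-z'|<2R}$. Let $\hat\mu=\int\mu\,dy\le m$, and let $A_j(z)$ be the average of $\hat\mu$ on $B'_{2^{1-j}R}(z)$. The double integral is then at most
$$C\int_{|z|\le4R}\hat\mu(z)\sum_{j\ge0}4^{-j}A_j(z)\,dz .$$
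If $2^j\le\sqrt R$, then \eqref{osc1} and Step 1 give
$$A_j\lesssim\min\{2^{jn}t^{-1-a},t^{-1}\}\le2^jt^{-1-a/n}.$$
The other values of $j$ contribute $O(1/R)$ to the sum. So the double integral is $O(R^nt^{-2-a-a/n})$, and \eqref{two} becomes
$$\int\frac{\mu^3\eta^2}{V^2}\lesssim R^nt^{-1-3a'}.$$
The negative part of $V-V_h$ is treated by replacing $h$ with $-h$ and $R$ with $2R$. This proves \eqref{osc3} with $a'$. By H\"older's inequality and Step 1, \eqref{osc1} with $a'$ follows.

\step3 \emph{The averaged equation.} Let $J(y,z)=\int K(y-y',z)g(y')\,dy'$. Then
\begin{equation}\label{J1}
0\le c_N|z|^{-n}-J(y,z)\lesssim|z|^{-n}\min\Big\{1,\frac{1+|y|}{|z|}\Big\}.
\end{equation}
Moreover, $\int_{|z|<R}K(y,z)\,dz=\kappa\ln(R/|y|)+\mathrm{const}+O(|y|/R)$. So there are a constant $b$ and a function $\beta$, with $\int g\beta=0$ and $|\beta|\lesssim1+|y|$, such that
\begin{equation}\label{J2}
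\int_{|z|<R}J(y,z)\,dz=\kappa\tau+\beta(y)+O\Big(\frac{1+|y|}R\Big),\qquad\tau:=t+b .
\end{equation}
Let $F(t)=\int_0^t\tilde m$. We claim that
\begin{equation}\label{aveq}
\av{\ln m}=\mathrm{const}+\kappa\tau\bar m-\kappa F+o(1/t).
\end{equation}

By \eqref{profile},
$$|\nabla w(y,z)|\lesssim q(z):=\int_{\R^n}|\xi|^{1-n}(1+|\xi|)^{-2}m(z-\xi)\,d\xi\lesssim1 .$$
Let $W(z)=\int gw\,dy$. Then $|w-W|\lesssim(1+|y|)q$. Since $m=\int ge^w\,dy$, it follows that
\begin{equation}\label{close}
\ln m=W+O(q^2),\qquad|V-gm|\lesssim mq\,e^{-P/2}.
\end{equation}
As $m$ is bounded, $m^2\lesssim\bar m^2+|m-\bar m|$. So Steps 1 and 2, together with Jensen's inequality for $q$, give
\begin{equation}\label{square}
\av{m^2+q^2}\lesssim t^{-1-a}.
\end{equation}
It is therefore enough to prove \eqref{aveq} with $W$ in place of $\ln m$.

Replacing $K(x')\one_{|x'|>1}$ by $c_N|z'|^{-n}\one_{|z'|>1}$ in the definition of $w$ changes $w$ by a constant. Hence $W=\mathrm{const}+I_1+I_2-\kappa F(t)$, where
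\begin{align*}
I_1(z)&=\int_{|z-z'|<R}J(y',z-z')V(x')\,dx',\\
I_2(z)&=\int\big(J(y',z-z')\one_{|z-z'|>R}-c_N|z'|^{-n}\one_{|z'|>R}\big)V(x')\,dx'.
\end{align*}
Let $|z|\le R$. In $I_2$, we may replace $J$ by $c_N|z-z'|^{-n}$ at the cost of $O(1/R)$, by \eqref{J1}. The resulting kernel is $O(R(R+|z'|)^{-n-1})$ and has zero integral in $z'$. So $I_2=O(t^{-1-a})$ by \eqref{tail}.

Next,
$$\av{I_1}=\iint_{|\xi|<R}J(y',\xi)\av{V(y',\cdot-\xi)}\,d\xi\,dy'.$$
By \eqref{profile} and \eqref{osc1},
$$\int\big|\av{V(y',\cdot-\xi)}-\bar V_R(y')\big|\,dy'\lesssim\min\{|\xi|/R,\ t^{-1-a}\}.$$
Since $J\le c_N|\xi|^{-n}$, we may replace $\av{V(y',\cdot-\xi)}$ by $\bar V_R(y')$ at the cost of $O(t^{-1-a}\ln t)$. By \eqref{J2}, $\av{I_1}=\kappa\tau\bar m+\int\beta\bar V_R\,dy+o(1/t)$. Finally, $\int\beta V\,dy=\int\beta(V-gm)\,dy=O(mq)$, and the average of this term is $o(1/t)$ by \eqref{square}. This proves \eqref{aveq}.

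\step4 \emph{The averaged stability inequality.} Let
$$\sigma=\frac1{|S^{n-1}|}\int_{\R^n}|e-z|^{-n}\big(|z|^{-n/2}-\one_{|z-e|<1}\big)\,dz .$$
By \eqref{riesz} and dominated convergence, $\sigma$ is the limit of $(Q(\frac n2-s,s)-1)/(2s)$ as $s\to0$. Thus
$$\sigma=\tfrac12\big(\psi(1)+\psi(\tfrac n2)\big)-\psi(\tfrac n4).$$
This expression decreases with $n$. For $n=7$ it equals $2\ln2+\frac15-\frac\pi2=0.015\ldots$ Hence
\begin{equation}\label{sigma}
\sigma>0\qquad\text{for }N\le11 .
\end{equation}

Let $G(t)=\kappa F(t)-\ln\tau+C_0$, where the constant $C_0$ will be fixed in Step 5. Fix a nonzero $\zeta_0\in C_c^\infty(1,2)$, and let $\zeta(t)=\zeta_0((\tau+\sigma)/T)$. We claim that
\begin{equation}\label{avstab}
\int\zeta^2\big((\tau+\sigma)^2G'+\sigma\big)\,dt\le o(T)\qquad\text{as }T\to\infty .
\end{equation}

Let $f(z)=|z|^{-n/2}\zeta(\ln|z|)$ and $\varphi=K*(gf)$. Take $t=\ln|z|$ in the window $T\le\tau+\sigma\le2T$, and write
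$$\varphi(y,z)=f(z)\int_{|\xi|<|z|}J(y,\xi)\,d\xi+\int J(y,z-z')\big(f(z')-f(z)\one_{|z-z'|<|z|}\big)\,dz'.$$
The first term is given by \eqref{J2}. In the second one, the last factor is $O(|z|^{-n/2-1}|z-z'|)$ for $|z-z'|<|z|/2$, and $O(|z'|^{-n/2})$ elsewhere. By \eqref{J1} and the inequality $\min\{1,A\}\le A^{1/2}$, replacing $J$ by $c_N|z-z'|^{-n}$ costs $O(|z|^{-(n+1)/2}(1+|y|))$. Since $|\zeta'|\lesssim1/T$, then replacing $\zeta(\ln|z'|)$ by $\zeta(t)$ costs $O(|z|^{-n/2}/T)$. What is left is $\kappa\sigma f(z)$. So, in the window,
$$\varphi(y,z)=|z|^{-n/2}\Big[\big(\kappa(\tau+\sigma)+\beta(y)\big)\zeta(t)+O\Big(\frac{1+|y|}T\Big)\Big].$$
It follows that
$$\int|\Delta\varphi|^2=\int gf\varphi=\kappa|S^{n-1}|\int\zeta^2(\tau+\sigma)\,dt+O(1).$$
On the other hand, the integral of $\tilde m$ over the window is $O(1)$ by Step 1. Using again $\int\beta V\,dy=O(mq)$ and \eqref{square}, we find that the integral of $V\varphi^2$ over the window equals
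$$\kappa^2|S^{n-1}|\int\zeta^2(\tau+\sigma)^2\tilde m\,dt+O(T^{1-a}).$$
Apply Lemma \ref{dual}(ii) with $\rho=e^{T/2}$, and substitute $\kappa\tilde m=G'+1/\tau$. This gives \eqref{avstab}.

As a first consequence, \emph{$G$ is bounded above}. Indeed, multiply \eqref{avstab} by $T^{-3}$ and integrate over $T_0<T<T_1$, with $T_0$ large and fixed. We obtain $\int\omega G'\,dt\le C$, uniformly in $T_1$, where
$$\omega(t)=\int_{(\tau+\sigma)/T_1}^{(\tau+\sigma)/T_0}r\,\zeta_0(r)^2\,dr .$$
This weight is bounded and supported in $\{T_0\le\tau+\sigma\le2T_1\}$. It equals a positive constant on $\{2T_0\le\tau+\sigma\le T_1\}$. On the two remaining intervals, the integral of $|G'|$ is $O(1)$ by Step 1. The assertion follows.

\step5 \emph{Let $X=\kappa\tau\bar m$. Then $X$ stays in a compact subset of $(0,\infty)$ and, for a suitable $C_0$,}
\begin{equation}\label{GX}
G=X-1-\ln X+o(1/t).
\end{equation}

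By \eqref{profile}, \eqref{wloc} and the upper bound on $G$, we have in $B'_R$
$$m\gtrsim e^{-\Lambda(2R)}\gtrsim e^{-\kappa F(t+\ln2)}\gtrsim1/t .$$
Together with Step 1, this bounds $X$ from both sides. It also shows that $p=m/\bar m$ is bounded below in $B'_R$ by a positive constant.

By H\"older's inequality in $(y,z')$, the quantity $|m(z)-\bar m|^3/(m(z)+\bar m)^2$ is at most the average over $z'\in B'_R$ of
$$\int\frac{|V(y,z)-V(y,z')|^3}{(V(y,z)+V(y,z'))^2}\,dy .$$
So \eqref{osc3} gives $\av{|p-1|^3/(p+1)^2}\lesssim t^{-3a}$. Since $\av p=1$, H\"older's inequality yields
$$0\le\ln\bar m-\av{\ln m}=\av{p-1-\ln p}\lesssim\Big\langle\frac{(p-1)^2}{p+1}\Big\rangle_R\lesssim t^{-2a}.$$
This is $o(1/t)$ because $a>1/2$. So \eqref{aveq} holds with $\ln\bar m$ on the left-hand side, and this is \eqref{GX}.

\step6 \emph{We have $G=o(1/t)$.}

Let $H=G-(X-1)/(n\tau)$. Since $\bar m'=n(\tilde m-\bar m)$,
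$$H'=\frac{X-1}\tau-\frac1{n\tau^2}.$$
By Step 5, $H$ is bounded, and there are $C_2,C_3>0$ such that
\begin{equation}\label{HX}
C_2(X-1)^2-o(1/t)\le H\le C_3(X-1)^2+o(1/t).
\end{equation}
Fix $\eps>0$, take $t_1$ large, and let $I$ be a connected component of $\{t>t_1:\ H>\eps/t\}$. On $I$ we have $|X-1|\gtrsim\sqrt H\ge\sqrt{\eps/t}$. So $H'$ has a constant sign on $I$, and $|H'|\ge c_0\sqrt H/t$ for some $c_0>0$. As $\sqrt H$ is bounded, $I$ is bounded. At its right endpoint $H=\eps/t$, so $H$ must be decreasing on $I$.

If the left endpoint of $I$ were larger than $t_1$, we would have there both $H=\eps/t$ and $(tH)'\ge0$. But $(tH)'\le H-c_0\sqrt H<0$ at such a point. So there is at most one component, and $H\le\eps/t$ for large $t$. By \eqref{HX}, $(X-1)^2=o(1/t)$, and Step 6 follows from \eqref{GX}.

\medskip
We can now conclude. By Step 6,
$$\int\zeta^2(\tau+\sigma)^2G'\,dt=-\int\big(\zeta^2(\tau+\sigma)^2\big)'G\,dt=o(T).$$
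So \eqref{avstab} reduces to $\sigma T\int\zeta_0^2\le o(T)$, which contradicts \eqref{sigma}. \hfill\qed

\section{The classification}

We prove here Theorems \ref{main} and \ref{outside}, and the first part of Theorem \ref{twelve}.

The function $U_{P,c}$ is stable in $\R^k$. It remains stable in $\R^N$, because $\int|\Delta_y\varphi|^2\le\int|\Delta\varphi|^2$ by Plancherel's theorem.

Conversely, let $5\le N\le12$ and let $u$ be stable outside a compact set. By Lemma \ref{bounded}, $u$ is bounded above. By Propositions \ref{low} and \ref{four}, its rank $k$ is at least $5$ if $N\le11$, and at least $2$ if $N=12$. Assume that $k\ge5$. Then $N-k\le7$. If $u$ is stable, Theorem \ref{rigid} gives $u=U_{P,c}(y)$.

In general, \eqref{urep} and \eqref{above} show that $0\le u-U_{P,c}\lesssim(1+|y|)^{4-k}$. It remains to consider bounded $y$ and sequences $|z_j|\to\infty$. By Lemma \ref{gauss}, a subsequence of the translates $u(y,z+z_j)$ converges locally uniformly. The limit is bounded above, and it is stable in all of $\R^N$. By dominated convergence, it satisfies \eqref{urep} with the same $P$ and $c$. By Theorem \ref{rigid}, it is $U_{P,c}$. Hence $u-U_{P,c}\to0$ at infinity. \hfill\qed

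\section{A stable solution of rank three in dimension $12$}

It remains to prove the second part of Theorem \ref{twelve}. Here $k=3$, $n=9$ and $K(0,z)=c_{12}|z|^{-8}$. Let $M=M_{9,1/2}$ and $m_*(z)=1/(\kappa|z|)$. We have $K(y,z)\le K(0,z)$ and $M(4)=Q(4,\frac12)=\frac{35}{36}$. So \eqref{riesz} shows that, for $f\ge0$,
\begin{equation}\label{schur}
\int f(y,z)\,dy\le m_*(z)|z|^{-4}\quad\Longrightarrow\quad K*f\le\tfrac{35}{36}|z|^{-4}.
\end{equation}
We first build a supersolution close to $gm_*$ which is an exact solution for large $|z|$. We then correct it using \eqref{schur}.

For $|f|\lesssim(1+|y|)gm_*$, and for a bounded radial function $\sigma$ on $\R^9$, define
\begin{align*}
\mathcal Wf(x)&=\int\big(K(x-x')-K(0,z')\one_{|z'|>1}\big)f(x')\,dx',\\
Df(x)&=\int\big(K(0,z-z')-K(x-x')\big)f(x')\,dx',\\
L\sigma(z)&=\int_{\R^9}\big(K(0,z-z')-K(0,z')\one_{|z'|>1}\big)m_*(z')\sigma(z')\,dz'.
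\end{align*}
The operator $D$ has a nonnegative kernel. If $\int f\,dy=m_*\sigma$, then $\mathcal Wf=L\sigma-Df$.

\step1 \emph{If $|f|\le(1+|y|)gm_*$, then $|Df|\lesssim(1+|y|)/|z|$.}

The difference $K(0,\xi)-K(\eta,\xi)$ is $O(|\xi|^{-8}\min\{1,|\eta|^2/|\xi|^2\})$. So it is $O(|\eta||\xi|^{-9})$, and its integral over $\xi\in\R^9$ is $O(|\eta|)$. Use the first bound for $|z'|<|z|/2$ and the second one elsewhere. This gives
$$\int\big(K(0,z-z')-K(\eta,z-z')\big)\frac{dz'}{|z'|}\lesssim\frac{|\eta|}{|z|}.$$
Now take $\eta=y-y'$ and integrate in $y'$.

\step2 \emph{There is a bounded linear operator $S$ on the bounded radial functions such that $\phi=Sf$ solves $\phi=L(\phi+f)+\mathrm{const}$.}

We use the variable $t=\ln|z|$. Let $A(t)$ be the average of $|e^te-\omega|^{-8}$ over $\omega\in S^8$, and let $A_1=A-\one_{t<0}$. The function $A_1$ has a logarithmic singularity at $0$ and decays exponentially at $\pm\infty$. We have
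$$L\sigma=A_1*\sigma-\int_0^t\sigma,\qquad\text{and in particular}\quad L1=\ln m_*+\mathrm{const}.$$
By \eqref{riesz} and analytic continuation, $\int A_1(t)e^{\gamma t}dt=M(\gamma)-1/\gamma$ near the imaginary axis.

Let $B=\delta_0-e^{-t}\one_{t>0}$. Convolution with $B$ is the operator $(1+\partial_t)^{-1}\partial_t$, and its kernel among functions of at most linear growth consists of the constants. So, for $\sigma=\phi+f$, our equation is equivalent to
$$(\delta_0-B*A_1)*\sigma=B*f .$$
Wiener's lemma states that if $a\in L^1(\R)$ and $1+\hat a$ does not vanish, then $\delta_0+a$ has a convolution inverse in $\delta_0+L^1(\R)$. Here the symbol is $\gamma(M(\gamma)-1)/(1-\gamma)$, with $\gamma\in i\R$. It equals $1$ at $\gamma=0$. By the reflection formula,
$$M(\gamma)=\frac{35\pi}{32}\cot\Big(\frac{\pi\gamma}2\Big)\frac{(2-\gamma)(4-\gamma)(6-\gamma)}{(1-\gamma)(3-\gamma)(5-\gamma)(7-\gamma)}.$$
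For $\xi>0$, the argument of $M(i\xi)$ is
$$-\frac\pi2+\sum_{j=1}^7(-1)^{j-1}\arctan\frac\xi j\in\Big(-\frac\pi2,0\Big).$$
So $M(\pm i\xi)\ne1$, and Wiener's lemma applies.

\step3 \emph{The supersolution.} Let $\delta>0$ be small and $\rho=\delta^{-3}$. Consider the pairs of measurable functions $\phi(|z|)$ and $E(y,|z|)$ such that $|\phi|\le\delta$ and $0\le E\le\delta^2(1+|y|)$. They form a complete metric space for the distance
$$\|\phi_1-\phi_2\|_\infty+\delta^{-1}\big\|(E_1-E_2)/(1+|y|)\big\|_\infty .$$
To such a pair we associate
$$\bar V=gm_*e^{\phi-E},\qquad f=e^\phi\int ge^{-E}\,dy-1-\phi,$$
and we map it to $(Sf,\ \one_{|z|>\rho}D\bar V)$.

We have $|f|\lesssim\delta^2$, and $f\in L^\infty$ depends on the pair with Lipschitz constant $O(\delta)$. By Step 1, the second component is at most $C\delta^3(1+|y|)$, and it has Lipschitz constant $O(\delta^2)$. So for small $\delta$ the map is a contraction of the space into itself. We also require that $\vartheta:=\frac{35}{36}e^\delta<1$.

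At the fixed point, $\int\bar V\,dy=m_*(1+\phi+f)$ and $\ln m_*+\phi=L(1+\phi+f)+\mathrm{const}$. Hence, for some constant $c$,
\begin{equation}\label{super}
\ln(\bar V/g)=c+\mathcal W\bar V+D_0,\qquad D_0:=\one_{|z|\le\rho}D\bar V\ge0 .
\end{equation}

\step4 \emph{The solution.} We solve
\begin{equation}\label{Theta}
\Theta=D_0+K*\big(\bar V(1-e^{-\Theta})\big)
\end{equation}
by monotone iteration, starting from $0$. Since $\bar V\le e^\delta gm_*$, \eqref{schur} gives $K*(\bar V|z|^{-4})\le\vartheta|z|^{-4}$. By Step 1,
$$\int\bar VD_0\,dy\lesssim|z|^{-2}\one_{|z|\le\rho}\lesssim m_*|z|^{-4},$$
so that $K*(\bar VD_0)\le C_4|z|^{-4}$. As $1-e^{-\Theta}\le\Theta$, the iterates stay below $D_0+C_4(1-\vartheta)^{-1}|z|^{-4}$. They converge to a solution $\Theta\ge0$ of \eqref{Theta}.

Let $V=\bar Ve^{-\Theta}$. By \eqref{Theta}, $\mathcal WV=\mathcal W\bar V-\Theta+D_0$. So \eqref{super} gives $V=e^u$ a.e., where
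$$u:=\ln g+c+\mathcal WV .$$
Since $V\lesssim1/|z|$, we have $V\in L^p_{loc}$ for $3<p<9$, and so $\mathcal WV$ is continuous. Thus $u$ is a continuous distributional solution of \eqref{eq}, hence a smooth one. It is stable by Lemma \ref{dual}(iii), because $K*(V|z|^{-4})\le|z|^{-4}$. Its quadratic part is $P$, because $\mathcal WV-w$ is constant. Finally,
$$u=\ln g+\ln m_*+\phi-E-\Theta\quad\text{a.e.},$$
and $\phi$, $E$ and $\Theta$ are bounded on $\{|z|\ge1+|y|\}$. This completes the proof of Theorem \ref{twelve}. \hfill\qed

\end{document}
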